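\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\LL}{\Lambda}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ooo}{\mathfrak{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
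\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\zan}{\mathbf{z}^{\mathrm{an}}}
\newcommand{\zalg}{\mathbf{z}^{\mathrm{alg}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dl}{dl}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
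\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\val}{val}

\begin{document}
\title[The signed main conjecture for CM elliptic curves]{On the signed main conjecture for CM elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Iwasawa theory, supersingular primes, Eisenstein cocycles, Rubin--Stark elements}
\subjclass[2020]{11G05; 11G15; 11G40; 11R23}

\begin{abstract}
Let $E$ be a CM elliptic curve over a totally real field $F^+$, and let $p$ be an odd supersingular prime which splits completely in $F^+$. B\"uy\"ukboduk proved the plus/minus main conjecture for $E$ up to powers of $p$. He assumed the Rubin--Stark conjecture, a strong form of it, Leopoldt's conjecture, an explicit reciprocity law and a non-vanishing conjecture. We prove the predicted equality of ideals integrally, with none of these assumptions, and for an arbitrary number field $F^+$. We also show that the strong Rubin--Stark conjecture is false.
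\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $E$ be an elliptic curve over a number field $F^+$ of degree $g$, with complex multiplication by an order in an imaginary quadratic field $K$. Let $p$ be an odd prime such that
\begin{equation}\label{eqn:hyp}
\begin{split}
&p \text{ is inert in } K \text{ and prime to the conductor of the order,}\\
&p \text{ splits completely in } F^+, \text{ and } E \text{ has good reduction above } p.
\end{split}
\end{equation}
The reduction is then supersingular. For $F^+=\QQ$, Kobayashi \cite{Ko} conjectured that Pollack's $p$-adic $L$-functions \cite{Po} generate the characteristic ideals of the plus and minus Selmer groups, and Pollack and Rubin \cite{PR} proved this by means of elliptic units. Kim and Park \cite{KP} and Forr\'as and Lei \cite{FL} treated further cases in which elliptic units are available.

Park and Shahabi \cite{PS} formulated the conjecture over a general totally real field. There the torsion points of $E$ need not be abelian over $K$, and no substitute for elliptic units is known. B\"uy\"ukboduk \cite[Theorem B]{Bu} proved one divisibility, after inverting $p$, under four assumptions:
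\begin{itemize}
\item[(a)] the Rubin--Stark conjecture \cite{Ru};
\item[(b)] Leopoldt's conjecture;
\item[(c)] an explicit reciprocity law relating Rubin--Stark elements to $L$-values of $E$;
\item[(d)] the non-vanishing of $L(E/F^+,\chi,1)$ for almost all cyclotomic characters $\chi$.
\end{itemize}
He obtained equality by assuming also
\begin{itemize}
\item[(e)] the strong Rubin--Stark conjecture of \cite[\S3.1]{Bu}.
\end{itemize}
The method was extended to CM abelian varieties in \cite{BL}, and the underlying theory of higher rank Euler systems has been much refined in \cite{BSS,BB}. Over a general base field these works still take Rubin--Stark elements as input. On the analytic side, Kings and Sprang \cite{KS2} have constructed locally analytic $p$-adic $L$-functions at non-ordinary primes.

In this article we prove the equality without (a)--(e) and without inverting $p$, and we disprove (e).

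\subsection*{Notation}
Put $F=F^+K$ and $\Phi=K_p$. Let $\ooo$ be the ring of integers of $\Phi$ and $W$ the completion of its maximal unramified extension. Let $\Gamma_\cyc=\Gal(F^\cyc/F)$ be the Galois group of the cyclotomic $\ZZ_p$-extension, fix a topological generator $\gamma$, and put $\LL_\cyc=W[[\Gamma_\cyc]]$.

A local point in the cyclotomic tower lies in Kobayashi's subgroup $E^+$ (resp.\ $E^-$) if its $\chi$-component vanishes for all $\chi\ne1$ whose order is an odd (resp.\ even) power of $p$. Imposing the condition $E^\pm\otimes\QQ_p/\ZZ_p$ at all primes above $p$ defines $\Sel_p^\pm(E/F^\cyc)$, as in \cite[\S6.2]{Bu}. We write $X^\pm$ for its Pontryagin dual.

Let $\omega_n^+$ (resp.\ $\omega_n^-$) be the product of $(\gamma^{p^i}-1)/(\gamma^{p^{i-1}}-1)$ over the even (resp.\ odd) $i$ with $1\le i\le n$. Let $\tau(\chi)$ be the Gauss sum of the Dirichlet character attached to a finite order character $\chi$ of $\Gamma_\cyc$. Finally, $\Omega_E$ is the product of the volumes of $E(F^+_v)$, $v\mid\infty$, with respect to a differential which is minimal at all primes above $p$.

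\subsection*{Statements of the results}
\begin{thma}
Assume \eqref{eqn:hyp}. For each sign there is a unique $L_p^\pm\in\LL_\cyc$ such that
\begin{equation}\label{eqn:interp}
\chi(L_p^\pm)=\left((-1)^{[n/2]}\frac{\tau(\chi)}{\chi(\omega_n^\mp)}\right)^{g}\,\frac{L(E/F^+,\chi^{-1},1)}{\Omega_E}
\end{equation}
for all $\chi$ of order $p^n>1$ with $(-1)^n=\pm1$. The module $X^\pm$ has a square presentation over $\ooo[[\Gamma_\cyc]]$, and
$$\Fitt(X^\pm)\,\LL_\cyc=L_p^\pm\,\LL_\cyc .$$
In particular $X^\pm$ is torsion if and only if one of the $L$-values in \eqref{eqn:interp} is non-zero, and then $L_p^\pm$ generates $\mathrm{char}(X^\pm)\LL_\cyc$.
\end{thma}

Evaluation at the trivial character gives an unconditional and exact form of \cite[Theorem C]{Bu}.

\begin{thmb}
Assume \eqref{eqn:hyp}. Then $\Sel_p(E/F^+)$ is finite if and only if $L(E/F^+,1)\neq0$. In that case $E(F^+)$ is finite and
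$$\val_p\big(L(E/F^+,1)/\Omega_E\big)=\val_p\,\#\Sha(E/F^+)[p^\infty].$$
\end{thmb}

Conjecture (e) concerns a character $\chi$ of $G_F$ of order prime to $p$, which is not the Teichm\"uller character and is non-trivial at every prime above $p$. It predicts that the Rubin--Stark elements in the compositum of $F$ with the $\ZZ_p^2$-extension of $K$ come from the $g$-th exterior power of Iwasawa cohomology. The equalities in \cite[Theorems A and B]{Bu} both depend on it.

\begin{thmc}
Let $K$ be any imaginary quadratic field. For infinitely many primes $p$ inert in $K$, there are a totally real field $F^+$ of degree $2p$ in which $p$ splits completely, and a quadratic character $\chi$ of $G_F$ as above, for which the strong Rubin--Stark conjecture fails.
\end{thmc}

\begin{rem}
Park and Shahabi also conjecture that $X^\pm$ is always torsion. We do not prove this. Theorem A shows that, for the two signs together, it is equivalent to (d). It holds for instance when $L(E/F^+,1)\ne0$. Like \cite[Theorem B]{Bu}, we need $p$ to split completely in $F^+$.
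\end{rem}

\begin{rem}
We construct $L_p^\pm$ directly and label it by the sign of the Selmer group. For $g=1$ we recover Pollack's pair up to a factor $-1$. For $g>1$ each prime above $p$ contributes one factor to \eqref{eqn:interp}, whereas the formula recorded in \cite[\S6.2]{Bu} has $\tau(\chi)/\chi(\omega_n^\mp)$ only once, together with a power of $p$. The exponent $g$ is the one which makes $L_p^\pm$ a product of Pollack's functions when $E$ comes from $\QQ$ and $F^+/\QQ$ is abelian. We understand the main conjecture with this normalization.
\end{rem}

\subsection*{Overview of the methods and layout of the paper}
We differentiate $p$-adic $L$-functions in directions ramified at auxiliary primes. At a finite order character $\chi$ of any extension of $K$, this gives a polynomial $A_\chi$ with two variables for each auxiliary prime. The units give a regulator $R_\chi$ in the same variables. A refined class number formula shows that $\prod A_\chi$ and $\prod R_\chi$ are proportional. For suitable auxiliary primes the $R_\chi$ are irreducible, and unique factorization leads to $A_\chi=u(\chi)R_\chi$ (Theorem \ref{thm:factor}). This identity takes the place of the Rubin--Stark elements. An estimate for highly ramified characters (Lemma \ref{lem:transfer}) carries it over to the cyclotomic twists of $E$, and takes the place of (c).

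Section \ref{sec:eis} constructs an Eisenstein symbol. It is a version of the cocycles of Sczech, Colmez--Schneps \cite{CS}, Bergeron--Charollois--Garc\'ia \cite{BCG} and Kings--Sprang \cite{KS1}, and its relation with $L$-values is due to these authors. We include a proof in the form that we need. Section \ref{sec:tame} defines the derivatives by the method of Spie\ss\ and Dasgupta--Spie\ss\ \cite{Sp,DS}. The class number formula proved there is an analogue of Colmez's residue formula \cite{Cz}, refined in the manner of \cite{Gr,MR2,Sa}. Sequences of primes and ultrafilters are used as in \cite{Sw}. Section \ref{sec:factor} contains the factorization. Section \ref{sec:main} proves Theorems A and B, using determinants as in \cite{BS} and a choice of primes as in \cite{MR1}. Section \ref{sec:strong} proves Theorem C.

\subsection{Notation and Hypotheses}\label{subsec:notation}
We fix embeddings of $\overline\QQ$ in $\CC$ and $\CC_p$, normalize $\val_p(p)=1$, and put $q=p^2$ and $\pi=-p$. Galois characters are viewed as characters of the finite ideles, with uniformizers corresponding to arithmetic Frobenius elements. We write $h_L$ for the class number of $L$ and $w_L$ for the number of its roots of unity.

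After an isogeny of degree prime to $p$, the curve $E$ has CM by $\oo_K$. Let $\psi$ be its Hecke character and $\rho:G_F\to\ooo^\times$ the action on $E[p^\infty]$. At each prime of $F$ above $p$, the formal group of $E$ is a Lubin--Tate group over $\ooo$ with parameter $\pi$. Let $\cG$ be the one given by our embedding, and let $z$ be its logarithm for the chosen differential.

Write the period lattice as $\Omega\fa_0$, with $\fa_0$ prime to $p$. For every fractional ideal $\fa$ prime to $p$, the curve $\CC/\Omega\fa$ has a model over $W$ with formal group $\cG$. We also write $z$ for its complex coordinate. Since $p$ is inert, all conjugates of $E$ are isogenous over $W$ by isogenies of degree prime to $p$, and a primitive period generates the period lattice at $p$. Hence $\Omega_E/\Omega^g$ is algebraic and lies in $W^\times$.

Many objects will depend on two integers $N$ and $m$, with $m$ large in terms of $N$. Fix an ultrafilter on the pairs $(N,m)$ which contains all sets $\{N\ge N_0,\ m\geq f(N)\}$. Let $\mathbf C$ be the ring of bounded families in $\CC_p$, modulo those which tend to zero along the ultrafilter. It is a complete valued field containing $\CC_p$. The families in $W$ give a complete discrete valuation ring $\mathbf W$ with uniformizer $p$. A bounded family defined up to $O(p^N)$ has a well-defined \emph{limit} in $\mathbf C$. Bounds are always independent of $N$ and $m$. For an abelian group $P$, we write $P^\flat=\prod_mP/\bigoplus_mP$ for the group of sequences defined for large $m$.

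\section{The Eisenstein symbol}\label{sec:eis}
In Sections \ref{sec:eis}--\ref{sec:factor}, $L$ is any extension of $K$ of finite degree $d$, and $p$ may ramify in $L$. The $K$-embeddings of $L$ give coordinates $z_1,\dots,z_d$ on $L\otimes_K\CC$ and $L\otimes_K\CC_p$. Put $\bN=N_{L/K}=z_1\cdots z_d$ and $dz=dz_1\wedge\dots\wedge dz_d$. Let $\cP$ be the set of non-zero $K$-linear forms $L\to K$.

\subsection{Complex theory}
For $\sigma=(\ell_1,\dots,\ell_d)\in\cP^d$ and a Schwartz function $\phi$ on the finite adeles of $L$, put
$$\Eis(\sigma,\phi)=\sum_{x\in L}\phi(x)\,\frac{d\ell_1(z)\wedge\dots\wedge d\ell_d(z)}{\ell_1(z-\Omega x)\cdots\ell_d(z-\Omega x)}.$$
This is zero unless $\sigma$ is a basis. For a basis, we write $\phi$ as a sum of products $\prod\phi_i\circ\ell_i$ and use Hecke summation in each variable.

Let $\Delta\subset\cP$ be a finite spanning set. We call $\phi$ \emph{smoothed for $\Delta$} if it has integral zero along all translates of each adelic line cut out by $d-1$ independent elements of $\Delta$. Suppose that $\phi$ is $\ZZ$-valued and smoothed for the basis $\sigma$. Then the $\phi_i$ can be taken $\ZZ$-valued with integral zero. So $\Eis(\sigma,\phi)$ is a sum of forms
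\begin{equation}\label{eqn:dlog}
d\log\vartheta_1(\ell_1z)\wedge\dots\wedge d\log\vartheta_d(\ell_dz),
\end{equation}
where $\vartheta_i$ is an elliptic function, for a small enough lattice, with divisor $\sum\phi_i(x)[\Omega x]$.

\begin{lemma}\label{lem:complex}
Suppose that $\phi$ is smoothed for a set $\Delta$ containing all the linear forms below.
\begin{itemize}
\item[(i)] $\sum_i(-1)^i\Eis((\ell_0,\dots,\widehat{\ell_i},\dots,\ell_d),\phi)=0$.
\item[(ii)] Let $U\subset\oo_L^\times\cap\ker\bN$ be torsion-free, of finite index and fixing $\phi$. Let $Z$ be a homogeneous chain representing a generator of $H_{d-1}(U,\ZZ)$. Let $\ell\in\cP$ have no zero in $L\cap\mathrm{supp}\,\phi$, and let $Z\ell$ be the chain of translates of $\ell$ given by $Z$. Then for $k\ge1$
$$(\partial_{z_1}\cdots\partial_{z_d})^{k-1}\frac{\Eis(Z\ell,\phi)}{dz}\Big|_{z=0}
=\pm\frac{(k-1)!^d}{\Omega^{kd}}\sum_{x\in L^\times/U}\frac{\phi(x)}{\bN(x)^k|\bN(x)|^{2s}}\Big|_{s=0}.$$
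The sign depends only on the generator.
\end{itemize}
\end{lemma}

\begin{proof}
For a positive definite Hermitian form $H$ and a vector $w$, write $H(w)=\sum s_iw_i$ with $s_i=\sum_jH_{ij}\overline{w}_j$. The $d$-form $\beta_w=e^{-H(w)}ds_1\wedge\dots\wedge ds_d$ in the variable $H$ is closed, because it is pulled back from a holomorphic top form in $s$. Put $\Theta=\sum_x\phi(x)\beta_{z-\Omega x}$.

Take $H=\sum_{\ell\in\Delta}t_\ell|\ell|^2+\sum t_iH_i$, where all $t\geq0$ and the $H_i$ are finitely many fixed positive definite forms. Let $z$ vary in a compact set which avoids the polar hyperplanes of those $\ell$ for which we allow $t_\ell\neq0$. Let $T$ be the largest $t$ and $\mu$ the least eigenvalue of $H$. We claim that $\Theta$ and each of its derivatives is $O(e^{-\epsilon(T+1/\mu)})$ for some $\epsilon>0$.

We have $H(z-\Omega x)\gg T$ on the support of $\phi$. This gives the bound $e^{-\epsilon T}$ up to a polynomial in $1/\mu$. Next, order $\Delta$ by decreasing $t_\ell$. The longest initial segment which does not span cuts out a line $Kv$, with $v$ in a fixed finite set. The remaining $t_\ell$ and all $t_i$ are $O(\mu)$, so $H(v)\ll\mu$. As $\phi$ is smoothed, $|\xi(v)|\gg1$ for every rational $\xi$ in the support of $\widehat\phi$. The dual form therefore satisfies $H^*(\xi)\ge|\xi(v)|^2/H(v)\gg1/\mu$. Poisson summation now gives the bound $e^{-\epsilon/\mu}$ up to a polynomial in $T$ and $1/\mu$. The geometric mean of the two bounds proves the claim.

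Thus $\Theta$ extends smoothly by zero to the degenerate $H$ in these cones. By Stokes' theorem, integration of $\Theta$ over the cone on a $d$-tuple of forms $|\ell|^2$, $H_i$ is a cocycle. On the cone spanned by $|\ell_1|^2,\dots,|\ell_d|^2$ we have
$$\beta_w=\det(\sigma)\bigwedge_i\overline{\ell_i(w)}\,e^{-t_i|\ell_i(w)|^2}dt_i,$$
so the integral is $\Eis(\sigma,\phi)/dz$. This proves (i).

For (ii), apply $(\partial_{z_1}\cdots\partial_{z_d})^{k-1}$ at $z=0$. The resulting cocycle is $U$-invariant. So its value on $Z$ does not change when the base point $|\ell|^2$ is replaced by $\sum|z_i|^2$. The new cones form a signed fundamental domain for $U$ acting on the diagonal forms $\sum t_i|z_i|^2$. Insert the factor $(t_1\cdots t_d)^s$. The integral is entire in $s$, and for large $s$ it unfolds to
$$\pm\Gamma(k+s)^d\sum_{x\in L^\times/U}\phi(x)\bN(\Omega x)^{-k}|\bN(\Omega x)|^{-2s}.\qedhere$$
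\end{proof}

\subsection{Integral structure}
Fix a prime $c\nmid p$ of $K$ and a prime $\fc\mid c$ of $L$ with $L_\fc=K_c$. Let $\phi_c^{(m)}$ be the function on $L\otimes_KK_c$ which is $N\fc\cdot1_{\fc^m}-1_{\fc^{m-1}}$ at $\fc$ and $1_{\oo_v}$ at the other primes $v\mid c$. Its integrals along the translates of a given rational line vanish for large $m$. Hence any function with this component at $c$ is smoothed for a given $\Delta$ when $m$ is large.

Let $L^{(c)}\supset L^{(pc)}$ be the groups of elements of $L^\times$ which are units above $c$, resp.\ above $pc$. Let $\cS$ be the group of $\ZZ$-valued Schwartz functions on the finite adeles away from $pc$, with the action $(a\phi)(x)=\phi(a^{-1}x)$. Put $\cS^0=\{\phi:\phi(0)=0\}$. For a tuple $\sigma$, let $\cS_\sigma$ consist of the functions supported where $\ell(x)\ne0$ for all $\ell\in\sigma$. The groups
$$\cC_j=\bigoplus_{\sigma\in\cP^j}\cS_\sigma\qquad(j\ge0,\quad \cC_0=\cS)$$
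form a complex under the simplicial boundary. It resolves $\ZZ$ through $\phi\mapsto\phi(0)$, and $\cC_{\geq1}$ resolves $\cS^0$. Indeed this can be checked on stalks, and at $x\neq0$ we get the augmented complex of all tuples from the non-empty set $\{\ell:\ell(x)\ne0\}$.

For an $\ooo$-lattice $\fa\subset L_p$, let $\cA(\fa)$ be the module of top forms over $W$ on the formal group $\cG\otimes_\ooo\fa$. Put $\cA=\cA(\oo_{L,p})$ and $\cD=\varprojlim_\fa\cA(\fa)$, where the transition maps are traces. The group $L_p^\times$ acts on $\cD$ by push-forward.

For $\sigma\in\cP^d$, $\phi\in\cS_\sigma$ and $m$ large, the forms $\Eis(\sigma,\phi\otimes\phi_c^{(m)}\otimes1_\fa)$ define an element of $\cD$. They are compatible with traces because $\Eis$ is additive and commutes with translations. So it is enough to check integrality for the cofinal lattices $\{x:\ell_i(x)\in p^n\ooo\text{ for all }i\}$. For these, the divisors of the $\vartheta_i$ in \eqref{eqn:dlog} consist of non-zero torsion points of order prime to $p$. Hence each $\vartheta_i$ is a constant times a unit on the formal group.

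By Lemma \ref{lem:complex}(i), the resulting map $\cC_d\to\cD^\flat$ kills boundaries. It therefore defines a morphism
$$\kappa:\cS^0\longrightarrow\cD^\flat[d-1]$$
in the derived category of $L^{(c)}$-modules. Over $L^{(pc)}$ we may project to $\cA^\flat$. All these modules are torsion-free, so $\kappa$ induces maps on homology after tensoring with any module of coefficients.

\subsection{The Euler class}
We recall the $p$-adic Fourier theory of \cite{ST}; see \cite{KS2} for several variables. There is a period $\Omega_p\in\CC_p$, with $0<\val_p\Omega_p<1$, such that $e^{\Omega_pz}$ is a homomorphism $\cG\to\widehat{\mathbb G}_m$ over $\oo_{\CC_p}$. Let $\mathfrak D$ be the different of $L_p/\Phi$. The formula
$$f=\int e^{\Omega_p\sum y_iz_i}\,d\mu(y)$$
identifies rigid forms $f\,dz$ on $\cG\otimes\oo_{L,p}$ with locally $\Phi$-analytic distributions $\mu$ on $\mathfrak D^{-1}$. The operator $\partial_{z_i}$ corresponds to multiplication by $\Omega_py_i$. Multiplication by $z_i$ is adjoint to $\Omega_p^{-1}\partial_{y_i}$.

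For $t\in\Phi/\ooo$, let $\mathbf e(t)$ be the value of $e^{\Omega_pz}$ at the torsion point $-\Omega t$. For a finitely supported function $\phi_p$ on $L_p/\oo_{L,p}$, put $\widehat\phi_p(y)=\sum_t\phi_p(t)\mathbf e(\Tr ty)$. Then
\begin{equation}\label{eqn:fourier}
\int\widehat\phi_p\,d\mu=\sum_t\phi_p(t)f(-\Omega t).
\end{equation}
Let $Y$ be the set of generators of $\mathfrak D^{-1}$. For a locally $\Phi$-analytic character $\lambda$ of $L_p^\times$, put
$$J_\lambda(f\,dz)=\Omega_p^{-d}\int_Y\lambda(y)\bN(y)^{-1}d\mu(y).$$
This functional is bounded on $\cA$. It is $\oo_{L,p}^\times$-invariant on the twist $\cA(\lambda)$.

\begin{prop}\label{prop:euler}
Let $\cU\subset L^{(pc)}$ be free of finite rank. The composite
$$\ZZ\longrightarrow\cS^0[1]\stackrel{\kappa}{\longrightarrow}\cA^\flat[d]\stackrel{J_1}{\longrightarrow}\CC_p^\flat[d],$$
viewed in $H^d(\cU,\CC_p^\flat)=\Hom(\wedge^d\cU,\CC_p^\flat)$, is
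$$u_1\wedge\dots\wedge u_d\longmapsto\pm(N\fc-1)\prod_{w\mid p}(1-Nw^{-1})\cdot\det\big(\log_pz_i(u_j)\big).$$
\end{prop}

\begin{proof}
Let $\cR$ be the module of rigid top forms over $\CC_p$. The $z_i$ form a regular sequence on $\cR$ and on $\cR^\flat$, and they cut out the reduced set of torsion points. So the augmented \v Cech complex
$$\check\cC^j=\prod_{\tau\in\cP^j}\cR^\flat[1/\ell(z):\ell\in\tau],$$
which computes local cohomology along $(z_1,\dots,z_d)$, has cohomology only in degree $d$.

Let $\phi\in\cS_\sigma$ with $\sigma\in\cP^j$, and let $\tau\in\cP^{d-j}$. The argument for integrality shows that $\Eis((\sigma,\tau),\phi\otimes\phi_c^{(m)}\otimes1_{\oo_{L,p}})$ lies in $\cR$ after multiplication by $\prod_{\ell\in\tau}\ell(z)$. By Lemma \ref{lem:complex}(i), these forms define, with suitable signs, an equivariant chain map $\cC_j\to\check\cC^{d-j}$. Its composite with the projection to $\check\cC^0=\cR^\flat$ represents our morphism $\ZZ\to\cR^\flat[d]$.

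Both complexes have cohomology in one degree. So the chain map is determined in the derived category by the image of $1\in\ZZ$, which can be read off from the iterated residues for one basis $\tau$. The image is the class of $\omega_0/z_1\cdots z_d$, where $\omega_0$ has the value $\pm(N\fc-1)dz$ at the origin and vanishes at the other torsion points.

This class lies in the equivariant Koszul complex with terms $\bigoplus_{|I|=j}z_I^{-1}\cR^\flat$, where $I\subset\{1,\dots,d\}$ and $z_I=\prod_{i\in I}z_i$. We pair that complex with the following complex of functions on $Y$:
$$\bigotimes_{i=1}^d\Big[\CC_p\oplus\CC_p\log_py_i\xrightarrow{\ \partial_{y_i}\ }\CC_p\,y_i^{-1}\Big].$$
The pairing sends $(\omega/z_I,f)$ to $\Omega_p^{|I|-d}\int_Yf\,d\mu_\omega$, where $f$ lies in the summand having the factor $y_i^{-1}$ exactly for $i\notin I$. It is equivariant and compatible with the differentials, and for $I=\emptyset$ it is $J_1$. The $i$-th factor above represents the class $\pm\log_pz_i\in H^1(\cU,\CC_p)$. So the class we want is the cup product of these $d$ classes, multiplied by $\pm\int_Yd\mu_{\omega_0}$. By \eqref{eqn:fourier}, this integral is $\pm(N\fc-1)$ times the density of $Y$ in $\mathfrak D^{-1}$.
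\end{proof}

The functional $J_1$ maps $\cA$ into a fractional ideal of $\oo_{\CC_p}$. Since $H^d(\cU,-)=\Hom(\wedge^d\cU,-)$ on trivial modules, the proposition also holds with coefficients in that ideal. We may therefore reduce it modulo $p^N$.

\section{Tame derivatives of $p$-adic $L$-functions}\label{sec:tame}
\subsection{Kolyvagin primes}
Let $K_N$ be the ray class field of $K$ modulo $p^N$. Fix an idele class character $\nu$ of $K$ with values in the principal units of $\CC_p$, which is unramified outside $p$ and restricts to the projection $\ooo^\times\to1+p\ooo$. We also write $\nu$ for $\nu\circ\bN$.

\begin{define}
Let $M/L$ be a finite Galois extension. A \emph{Kolyvagin prime} of $M/L$ is a sequence $\fl=(\fl_N)$ of primes of $L$ such that $\fl_N$ splits completely in $MK_N$. It is equipped with bases $\{\ord,\dl\}$ of the groups $\Hom(L_{\fl_N}^\times,\ZZ/p^N)$, where $\ord$ is the valuation.
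\end{define}

We drop the index $N$. The letter $S$ denotes a set of $r$ Kolyvagin primes, distinct for each large $N$. We put $h_\fl=x_\fl\dl+y_\fl\ord$, where $x_\fl,y_\fl$ are variables, and $h=(h_\fl)_{\fl\in S}$.

\begin{lemma}\label{lem:GW}
Let $T$ be a finite set of primes of $L$. Let $L_1/L$ be a finite abelian extension not contained in $L(\mu_{p^\infty})$. For each large $N$ there are
\begin{itemize}
\item a set $Q$ of boundedly many primes outside $S\cup T$, unramified and not completely split in $L_1$, and
\item a homomorphism $\eta$ from the idele class group to $H=\prod_{\fl\in S}L_\fl^\times/p^N$,
\end{itemize}
such that $\eta$ is the natural map at $S$, is trivial at $T$, and is unramified outside $S\cup Q$.
\end{lemma}

\begin{proof}
Enlarge $T$ so that it contains the primes above $p$ and generates the class group. Let $P$ be the group of $(S\cup T)$-units. Since $H$ is injective over $\ZZ/p^N$, it suffices to find $Q$ such that $P/p^N\to\prod_{v\in Q}\oo_v^\times/p^N$ is injective. As $p$ is odd, $P/p^N$ injects into $L(\mu_{p^N})^\times/p^N$. The Galois group of $L_1(\mu_{p^N},P^{1/p^N})$ over $L(\mu_{p^N})$ has boundedly many generators, and these can be chosen non-trivial on $L_1$. Take primes with these Frobenius elements.
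\end{proof}

Let $I$ be the ideal generated by all $x_\fl,y_\fl$, and fix $t\geq1$. The rule $a\mapsto(1+x_\fl)^{-\dl a}(1+y_\fl)^{-\ord a}$ on $L_\fl^\times$ defines, up to $O(p^N)$, a homomorphism $H\to(\ZZ_p[x,y]/I^t)^\times$. We use it to view $\eta$ as a character with $\eta_\fl^{-1}\equiv1+h_\fl \bmod I^2$.

\subsection{The derivatives}
Let $\lambda=\chi^{-1}\nu^k$, where $\chi$ is a character of $\Gal(M/L)$ and $k\ge0$, $k\neq2$. Then $\lambda(\fl)\equiv1\bmod p^N$ for $\fl\in S$. We choose $c$ so that $\lambda$ is unramified above $c$. Let $\lambda_\infty(x)=\lambda(x)\bN(x_p)^{-k}$ be the associated algebraic Hecke character. Put
$$\cE(\lambda)=\prod_{w\mid p}\varepsilon(\lambda_{\infty,w},0)\,L(\lambda_{\infty,w}^{-1},1),\qquad
e_\fc(\lambda)=\lambda(\fc)^{m-1}\big(N\fc\,\lambda(\fc)-1\big).$$
The $\varepsilon$-factors are taken for $\mathbf e\circ\Tr$ and self-dual measures. Both quantities are finite and non-zero because $k\ne2$.

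Let $Q$ be a non-empty finite set of primes outside $S$ and prime to $pc$. Assume that it contains the primes away from $p$ where $\lambda$ ramifies. Define a test function $\phi^S$ away from $S$ and $pc$ by taking $\lambda_v^{-1}1_{\oo_v^\times}$ at $v\in Q$ and $1_{\oo_v}$ elsewhere. It vanishes at $0$.

For $\fl\in S$ and $a\in L_\fl^\times$, put $\fs_\fl(a)=(a-1)(h_\fl1_{\oo_\fl})$. This function equals $-h_\fl(a)$ near $0$. So $\fs_\fl$ is a cocycle with values in the Schwartz functions on $L_\fl$.

Let $\cU_S$ be a complement to the roots of unity in the $S$-units, and let $[\cU_S]$ generate $H_{d-1+r}(\cU_S,\ZZ)$. Define
\begin{equation}\label{eqn:xi}
\xi=\sum_b\lambda(b)\Big(\bigcup_{\fl\in S}\fs_\fl\cup\phi^S(b\,\cdot)\Big)\cap[\cU_S]\ \in\ H_{d-1}\big(L^{(pc)},\cS^0\otimes(\oo_{\CC_p}/p^N)(\lambda_p)\big).
\end{equation}
Here $b$ runs over ideles away from $S$ and $pc$ which represent the $S$-class group. The class does not depend on the representatives, since $L^{(pc)}$ acts trivially on its own homology. Changing $\cU_S$ changes it by $w_L$-torsion. Put
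$$A_S^Q(\lambda)=\frac{\cE(\lambda)}{w_L\,N\mathfrak D^{1/2}\,e_\fc(\lambda)}\,J_{\lambda_p}\kappa(\xi).$$
This is a bounded multilinear form in the $h_\fl$, defined up to $O(p^N)$. For $S=\emptyset$ no reduction modulo $p^N$ is needed. The same formula then defines $A_\emptyset^{S\cup Q}(\lambda\eta)\in\CC_p[H]$, with bounded denominators, when $\eta$ is trivial above $pc$.

We shall repeatedly use the following form of Shapiro's lemma.
\begin{itemize}
\item[$(*)$] Let $v\notin S$. Let $\fs$ be a cocycle on $L_v^\times$ with values in the Schwartz functions twisted by $\lambda_v^{-1}$. Suppose that it vanishes on units and takes the value $-f$ on uniformizers. Then the class \eqref{eqn:xi} formed with $S\cup\{v\}$ and $\fs$ equals the class formed with $S$ and the test function $f$ at $v$.
\end{itemize}
Indeed, let $n$ be the order of $v$ in the $S$-class group. Then $\cU_{S\cup\{v\}}=\cU_S\times a^\ZZ$ with $\ord_va=n$, and $-\fs(a)$ is the sum of $n$ twisted translates of $f$. These account for the additional ideal classes. We fix the signs of the generators $[\cU_S]$ so that $(*)$ holds as stated.

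\begin{prop}\label{prop:derivative}
For a suitable sign of $[\cU_\emptyset]$, the following hold.
\begin{itemize}
\item[(i)] If $k\ge1$, then $A_\emptyset^Q(\lambda)=(k-1)!^d\,L^Q(\lambda_\infty,0)/(\Omega\Omega_p)^{kd}$, where $L^Q$ omits the Euler factors at $Q$.
\item[(ii)] $A_S^{Q\cup\{v\}}(\lambda)=(1-\lambda(v))A_S^Q(\lambda)$. Putting $h_\fl=\ord$ in $A_{S\cup\{\fl\}}^Q(\lambda)$ gives $A_S^Q(\lambda)$.
\item[(iii)] Let $\eta$ take values in $1+I$ in a truncated polynomial ring, up to $O(p^N)$ as above. Suppose that it is unramified outside $S\cup Q$ and trivial above $pc$, and write $\eta_\fl^{-1}\equiv1+h_\fl\bmod I^2$. Then
$$A_\emptyset^{S\cup Q}(\lambda\eta)\equiv A_S^Q(\lambda)(h)\pmod{I^{r+1}}.$$
\end{itemize}
Parts \textup{(ii)} and \textup{(iii)} are understood up to $O(p^N)$.
\end{prop}

\begin{proof}
(i) Choose $\phi_p$ with $\widehat\phi_p=\lambda_{\infty,p}1_Y$. Every element of $\cS^0$ is a sum of functions $\phi\in\cS_{(\ell)}$. For such $\phi$ and small $U$, the class $[U]\otimes\phi$ is represented in $\cC_d$ by $(Z\ell,\phi)$. By \eqref{eqn:fourier} and Lemma \ref{lem:complex}(ii), $w_L^{-1}J_{\lambda_p}\kappa(\xi)$ is therefore $\pm(k-1)!^d(\Omega\Omega_p)^{-kd}$ times the zeta integral
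$$\int(\phi^\emptyset\otimes\phi_c^{(m)}\otimes\phi_p)(x)\,\lambda_\infty(x)|x|^s\,d^\times x\,\Big|_{s=0},$$
in which the unit ideles have volume $1$. The factor at $c$ is $e_\fc(\lambda)$ times the Euler factors. By Tate's local functional equation, the factor at $p$ is $N\mathfrak D^{1/2}/\cE(\lambda)$ times the Euler factors.

(ii) The first identity follows from $1_{\oo_v^\times}=1_{\oo_v}-1_{\varpi_v\oo_v}$ by translating $b$. The second is a case of $(*)$.

(iii) Apply $(*)$ for $\lambda\eta$ at each $\fl$, with the cocycle $a\mapsto(a-1)(\eta_\fl^{-1}1_{\oo_\fl})$. Subtracting the coboundary of $1_{\oo_\fl}$ gives $a\mapsto(a-1)((\eta_\fl^{-1}-1)1_{\oo_\fl})$. This cocycle has values in $I$ and is congruent to $\fs_\fl$ modulo $I^2$. Now take the cup product over $S$.
\end{proof}

Let $A_S(\lambda)\in\mathbf C[x,y]$ be the limit of $A_S^Q(\lambda)/\prod_{v\in Q}(1-\lambda(v))$, where $\lambda(v)=0$ if $\lambda$ ramifies at $v$. Here $Q$ is any set for which the denominator stays away from zero. Choose a prime $\fd$ with $\log_p\nu(\fd)\ne0$, and define
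$$A_\chi=A_S(\chi^{-1})\quad(\chi\ne1),\qquad A_1=-\lim A_S^{\{\fd\}}(1)/\log_p\nu(\fd).$$
Let $k$ tend to $0$ $p$-adically through positive multiples of $q-1$. Then $J_{\lambda_p}$ converges uniformly on $\cA$. Hence
\begin{equation}\label{eqn:limit}
A_\chi/\cE(\chi^{-1})=\lim_k\,k^{\delta}A_S(\chi^{-1}\nu^k)/\cE(\chi^{-1}\nu^k),
\end{equation}
where $\delta=1$ if $\chi=1$ and $\delta=0$ otherwise.

If $L\subset L'\subset M$, the primes above $S$ are Kolyvagin primes of $M/L'$. When we compare polynomials over $L'$ and over $L$, we use the variable $h_\fl$ at every prime above $\fl$.

\begin{prop}\label{prop:artin}
The polynomial $A_\chi$ does not depend on $\fc$. If $\chi_i$ are characters of subgroups of $\Gal(M/L)$ with $\sum n_i\Ind\chi_i=0$, then
$$\prod_{n_i>0}A_{\chi_i}^{n_i}=\prod_{n_i<0}A_{\chi_i}^{-n_i}.$$
\end{prop}

\begin{proof}
The homomorphism $\log_p\nu$ cuts out a $\ZZ_p^2$-extension. Apply Lemma \ref{lem:GW} with a large layer of it as $L_1$, and with $T$ containing the primes above $p$ and above all the smoothing primes. Add to $Q$ the prime $\fd$ and the primes away from $p$ which ramify in $M$. For fixed $k>2$, the Euler factors of $\chi_i^{-1}\nu^k$ above $Q$ are then bounded away from zero.

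By Proposition \ref{prop:derivative}(i) and Artin formalism, the elements $A_\emptyset^{S\cup Q}(\chi_i^{-1}\nu^k\eta)$ satisfy the relation and do not depend on $\fc$. Take lowest terms by Proposition \ref{prop:derivative}(iii), and cancel the Euler factors above $Q$, which satisfy the relation too. We find that the $A_S(\chi_i^{-1}\nu^k)$ satisfy it.

By inductivity of local factors \cite[\S3]{Ta}, $\prod\cE(\chi_i^{-1}\nu^k)^{n_i}$ is independent of $k$, including $k=0$. By Frobenius reciprocity, $\sum_{\chi_i=1}n_i=0$. The proposition now follows from \eqref{eqn:limit}.
\end{proof}

\subsection{A refined class number formula}\label{subsec:reg}
Put $G=\Gal(M/L)$, $\UU=\oo_M^\times\otimes\CC_p$ and $\ft=\ker(\Tr:M\otimes_K\CC_p\to\CC_p)$. The $G$-modules $\UU$ and $\ft$ are isomorphic. For $\fl\in S$, choose $\mathfrak L\mid\fl$ and a generator $\varpi_\fl$ of $\mathfrak L^{h_M}$. The elements $\varpi_\fl^{1/h_M}$ identify $\oo_{M,S}^\times\otimes\CC_p$ with $\UU\oplus\CC_p[G]^S$. We have $\log_pN_{M/K}\varpi_\fl=O(p^N)$. So the $p$-adic logarithm, together with the maps $h_\fl$ at the conjugates of $\mathfrak L$, gives in the limit an equivariant map
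$$B=B(h):\UU\oplus\CC_p[G]^S\longrightarrow\ft\oplus\CC_p[G]^S.$$
Its coefficients lie in $\CC_p$ by compactness.

Let $B_\chi$ be its restriction to the $\chi$-eigenspaces, and put $R_\chi=\det B_\chi$. We use any basis of $\UU^\chi$. On $\ft^\chi$ we use the coordinates given by extensions to $M$ of $z_1,\dots,z_d$, omitting $z_d$ if $\chi=1$. Then $R_\chi$ is multilinear in the $h_\fl$, and putting $h_\fl=\ord$ removes $\fl$ from $S$. By Frobenius reciprocity, the $R_\chi$ satisfy the relations of Proposition \ref{prop:artin} up to non-zero constants.

\begin{prop}\label{prop:cnf}
If $R_1$ is computed with fundamental units of $L$, then $A_1=\pm(h_L/w_L)R_1$.
\end{prop}

\begin{proof}
Put $S'=S\cup\{\fd\}$, and apply $(*)$ at $\fd$ with the cocycle $a\mapsto(a-1)1_{\oo_\fd}$. This cocycle is the extension class of the map which evaluates Schwartz functions on $L_\fd$ at zero. Hence each term of $\xi$ is the image of $\pm(\bigcup_\fl h_\fl)\cap[\cU_{S'}]$ under the boundary map of $0\to\cS^0\to\cS\to\ZZ\to0$.

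We have $\cE(1)=N\mathfrak D^{1/2}\prod_{w\mid p}(1-Nw^{-1})^{-1}$. So Proposition \ref{prop:euler} gives
$$A_S^{\{\fd\}}(1)=\pm\#\Cl_{S'}(L)\cdot\det\big(\log_pz_1,\dots,\log_pz_d,(h_\fl)\ \big|\ \cU_{S'}\big)+O(p^N).$$
The sum of the first $d$ rows is $\log_p\bN$. On $\cU_{S'}$ this equals $-\log_p\nu(\fd)\ord_\fd+O(p^N)$. Expanding along it gives
$$A_1=\pm\lim\#\Cl_S(L)\cdot\det\big(\log_pz_1,\dots,\log_pz_{d-1},(h_\fl)\ \big|\ \cU_S\big).$$
Finally, the image of $\cU_S$ in $\ZZ^S$ under the valuations has index $h_L/\#\Cl_S(L)$.
\end{proof}

\section{Factorization of the class number formula}\label{sec:factor}
We write $L(\chi)$ for the field cut out by $\chi$. The aim of this section is the following result.

\begin{thm}\label{thm:factor}
Let $L/K$ be finite and let $\chi$ be a finite order character of $G_L$. There is $u(\chi)\in\mathbf C^\times$ such that $A_\chi=u(\chi)R_\chi$ for every set $S$ of Kolyvagin primes of $L(\chi)/L$.
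\end{thm}

\subsection{Generic sets of primes}
Adding a Kolyvagin prime with variables $x_0,y_0$ replaces $B$ by
\begin{equation}\label{eqn:block}
\begin{pmatrix}B&X\mathbf c\\ x_0\mathbf b&y_0+x_0\mathbf a\end{pmatrix}.
\end{equation}
Here $\mathbf a,\mathbf b,\mathbf c$ are constant equivariant maps. The map $X$ is the identity on $\ft$ and is multiplication by $x_\fl$ on the $\fl$-th summand.

\begin{lemma}\label{lem:cheb}
The pairs $(\mathbf b,\mathbf c)$ which arise in this way are Zariski dense among all pairs of equivariant maps.
\end{lemma}

\begin{proof}
Let $P$ be generated by fundamental units of $M$ and the conjugates of the $\varpi_\fl$. It has bounded index in the $S$-units. Put $M'=M(\mu_{p^N},P^{1/p^N})$. Let $M''$ be the ray class field of $M$ modulo $p^N$ and the primes above $S$. The $w_M$-th powers in $\Gal(M'/M(\mu_{p^N}))$ lie in the commutator subgroup of $\Gal(M'/M)$. So, by Kummer theory, $\Gal(M'/M'\cap M'')$ contains $p^C\Hom(P,\mu_{p^N})$ for a constant $C$.

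Prescribe a small element of $M\otimes\QQ_p$ with trace zero over $\Phi$, and elements of $\ZZ_p$ indexed by the primes above $S$. Choose $\alpha\in M$ congruent modulo $p^N$ to the exponential of the former, and with the latter as its values of $\dl$. Then $N_{M/K}\alpha\equiv1\bmod p^N$. Thus the Artin symbol of $(\alpha)$ is trivial on $MK_N$, and that of $(\alpha^{w_M})$ is also trivial on $M'\cap M''$.

By Chebotarev's theorem there is a prime $(\varpi)$ of degree one, with $\varpi$ congruent to $\alpha^{w_M}$ modulo the above modulus, whose power residue symbol on $P$ is any given element of $p^C\Hom(P,\ZZ/p^N)$. Use this symbol as $\dl$ on units. In the limit, the pairs so obtained contain the image of a $\ZZ_p$-lattice which spans the space of all pairs over $\CC_p$.
\end{proof}

\begin{define}
We call $S$ \emph{generic} for $M/L$ if
\begin{itemize}
\item $B$ is invertible over $\CC_p(x,y)$;
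\item the $R_\chi$, for the characters $\chi$ of $G$, are irreducible and pairwise non-proportional;
\item on each non-zero $\UU^\chi$, the map $\dl$ at some prime above $S$ is non-zero.
\end{itemize}
\end{define}

\begin{lemma}\label{lem:generic}
Every $S$ is contained in a generic set.
\end{lemma}

\begin{proof}
Suppose that $B$ is singular. Its kernel and cokernel are isomorphic $G$-modules. So for general $\mathbf b,\mathbf c$, the map $X\mathbf c\mathbf b$ induces a non-zero map from the kernel to the cokernel. With $\epsilon=x_0/y_0$, the Schur complement in \eqref{eqn:block} is $B-\epsilon X\mathbf c\mathbf b+O(\epsilon^2)$, which has smaller corank. By Lemma \ref{lem:cheb} we may therefore assume that $B$ is invertible, and also that $S\ne\emptyset$.

Adding one more prime replaces $R_\chi$ by
$$R_\chi'=(y_0+\mathbf a_\chi x_0)R_\chi-x_0P_\chi,\qquad P_\chi=\mathbf b_\chi\adj(B_\chi)X\mathbf c_\chi .$$
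Let $f$ be an irreducible factor of $R_\chi$. Being multilinear, $R_\chi$ is square-free. So $B_\chi$ has corank one modulo $f$, and $\adj(B_\chi)\not\equiv0$. If $\adj(B_\chi)X\equiv0$, then $f$ is a multiple of some $x_\fl$ and the $\fl$-th row of $B_\chi$ vanishes modulo $x_\fl$. This is false, since that row contains $y_\fl\ord$. Hence $P_\chi$ is prime to $R_\chi$ for general $\mathbf b,\mathbf c$, and then $R'_\chi$ is irreducible.

If $R'_\chi$ and $R'_{\chi'}$ are proportional and $\chi\neq\chi'$, then $P_\chi/R_\chi-P_{\chi'}/R_{\chi'}$ is constant. This is a proper closed condition on $(\mathbf b,\mathbf c)$, as we see by taking $\mathbf b_{\chi'}=0$. The third requirement also holds for general $\mathbf b$. We conclude by Lemma \ref{lem:cheb}.
\end{proof}

\begin{lemma}\label{lem:perm}
For each finite order character $\chi$ of $G_L$, there are a unique power $s_L(\chi)$ of $\chi$ and an element $u(\chi)\in\mathbf C^\times$ such that $A_\chi=u(\chi)R_{s_L(\chi)}$ for all $S$. If $L'/L$ is finite abelian, then $s_{L'}(\chi|_{L'})=s_L(\chi)|_{L'}$.
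\end{lemma}

\begin{proof}
Let $S$ be generic. Apply Proposition \ref{prop:cnf} over $L(\chi)$, and then Proposition \ref{prop:artin}. We find that $\prod A_{\chi'}$ is a non-zero constant times $\prod R_{\chi'}$, where $\chi'$ runs over the powers of $\chi$. All factors have degree $r$, and the $R_{\chi'}$ remain irreducible over $\mathbf C$. So $A_\chi$ is a constant multiple of exactly one $R_{\chi'}$.

This identity passes to subsets of $S$ by putting $h_\fl=\ord$. Any two generic sets lie in a third, where we identify primes that agree along the ultrafilter. So $\chi'$ and the constant do not depend on $S$.

Write $s_{L'}(\chi|_{L'})=\chi^a|_{L'}$. By Proposition \ref{prop:artin}, $\prod_\theta A_{\chi\theta}$ is proportional to $\prod_\theta R_{\chi^a\theta}$, where $\theta$ runs over the characters of $\Gal(L'/L)$. Taking $S$ generic for $L'(\chi)/L$ shows that $s_L(\chi)$ is one of the $\chi^a\theta$.
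\end{proof}

\subsection{Identifying the factors}
It remains to prove $s_L(\chi)=\chi$. We first do this for some characters of $K$, where we can use elliptic units.

\begin{lemma}\label{lem:base}
If a finite order character $\theta$ of $G_K$ is unramified at $p$ and $\theta(p)\ne1$, then $s_K(\theta)=\theta$.
\end{lemma}

\begin{proof}
Let $S$ be generic for $K(\theta)/K$. Take $\eta$ and $Q\neq\emptyset$ from Lemma \ref{lem:GW}, with $L_1=K(\theta)$ and $T=\{p,c\}$. Add the ramified primes of $\theta$ to $Q$. Let $\ff$ be a modulus for $\theta^{-1}\eta$ with support $S\cup Q$.

Let $\phi$ be the test function with components $1_{1+\ff\oo_v}$ at $v\mid\ff$, $\phi_c^{(m)}$ at $c$, and $1_{\oo_v}$ elsewhere. Write its Eisenstein form as $d\log\vartheta$. By \eqref{eqn:fourier},
$$J_1(d\log\vartheta)=q^{-1}\log_p\epsilon,\qquad \epsilon=\vartheta(0)^q\Big/\prod_{t\in\cG[p]}\vartheta(t).$$
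By the main theorem of complex multiplication, replacing $\phi$ by $\phi(b\,\cdot)$ conjugates $\epsilon$ by the Artin symbol of the idele $b$. So $\epsilon$ lies in the ray class field modulo $\ff$. It is a unit outside $\ff$, because there the divisor of $\vartheta$ does not meet the $p$-torsion. Consequently $A_\emptyset^{S\cup Q}(\theta^{-1}\eta)$ equals $\sum_\sigma\theta^{-1}\eta(\sigma)\log_p\sigma\epsilon$, up to a constant with non-zero limit. This sum is the logarithm at $p$ of the corestriction $\boldsymbol\epsilon$ of the Kummer class of $\epsilon$.

For a finitely generated module $P$ over $\ZZ_p[\theta][x,y]/I^{r+2}$, consider the groups
$$H^i\big(\oo_{K,S\cup Q\cup\{p\}},(P/p^n)(1)\otimes\theta^{-1}\eta\big).$$
For fixed $n$ their orders are bounded. Take the ultraproduct, then the inverse limit over $n$, and then invert $p$. This gives functors $\mathbf H^i(P)$ with long exact sequences, and $\mathbf H^0=0$. The character $\theta$ is non-trivial at every prime of $Q\cup\{p\}$. So Kummer theory identifies $\mathbf H^1(\ZZ_p[\theta])\otimes\CC_p$ with the source of $B_\theta$.

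By Proposition \ref{prop:derivative}(iii), $\log_p\boldsymbol\epsilon$ is congruent modulo $I^{r+1}$ to a non-zero multiple of $A_\theta\ne0$. So $\boldsymbol\epsilon$ has a non-zero lowest term $\boldsymbol\epsilon_t\in\mathbf H^1(I^t/I^{t+1})$ with $t\le r$. This term lifts to $I^t/I^{t+2}$. At $\fl\in S$ the obstruction to lifting is cup product with $h_\fl$, so $h_\fl(\boldsymbol\epsilon_t)=0$ by local class field theory. Thus $B_\theta\boldsymbol\epsilon_t=\log_p(\boldsymbol\epsilon_t)\,e$, where $e$ is the basis vector of $\ft^\theta$. As $B_\theta$ is invertible, $\log_p\boldsymbol\epsilon_t\ne0$, and so $t=r$. Hence $R_\theta\boldsymbol\epsilon_r$ is a non-zero constant multiple of $A_\theta\adj(B_\theta)e$.

Suppose that $R_\theta\nmid A_\theta$. Then $R_\theta$ divides $\adj(B_\theta)e$, which has degree $r$. So $B_\theta^{-1}e$ is a non-zero constant vector killed by $\ord$ and $\dl$ at all primes above $S$. It spans the line $\UU^\theta$, which contradicts genericity.
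\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
We may assume that $\chi$ has order $e>1$. Let $M_0$ be the Galois closure of $L(\chi)/K$. By the Grunwald--Wang theorem, there is a character $\theta$ of order $e$ as in Lemma \ref{lem:base} which is totally ramified at a prime unramified in $M_0$. Then $K(\theta)$ is linearly disjoint from $M_0$.

Write $s_{M_0}(\theta)=\theta^a$. By Lemma \ref{lem:perm}, $s_{L'}(\theta)=\theta^a$ whenever $K\subset L'\subset M_0$ and $M_0/L'$ is cyclic. For any intermediate field $L'$, Artin's induction theorem writes a multiple $n\theta|_{L'}$ as an integral combination of characters induced from such fields. By Proposition \ref{prop:artin}, $A_\theta^n$ is proportional to $R_{\theta^a}^n$ over $L'$ when $S$ is generic for $M_0(\theta)/L'$. So $s_{L'}(\theta)=\theta^a$ for every $L'$. The case $L'=K$ gives $a\equiv1\bmod e$. Hence $s_L(\theta)=\theta$.

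Now write $s_L(\chi)=\chi^b$. Restricting to $L(\theta)$ and to $L(\chi)$ shows that $s_L(\chi\theta)=\chi^b\theta$. This must be a power of $\chi\theta$, so $b\equiv1\bmod e$.
\end{proof}

\section{The signed main conjecture}\label{sec:main}
We now take $L=F$, so that $d=g$ and $F_p=\Phi^g$. Put $F_n=F(E[p^n])$. Through $\rho$ we identify $\Gal(F(E[p^\infty])/F)$ with $\ooo^\times$. Each prime above $p$ is totally ramified in this tower, and its completion is the Lubin--Tate tower. We have $F_N\subset F_1K_N$. So Kolyvagin primes of $F_1/F$ are, for large $N$, Kolyvagin primes of every $F_n/F$.

Let $\omega_E$ be the Teichm\"uller character of $\ooo^\times$. Then $\rho^{-1}=\omega_E^{-1}\nu$. Fix $j$ prime to $q-1$. Let $\LL\cong W[[1+p\ooo]]$ be the $\omega_E^j$-component of $W[[\ooo^\times]]$, and put $\boldsymbol\LL=\mathbf W[[1+p\ooo]]$. The character $\omega_E^j$ is ramified at every bad prime of $E$. On inertia at $p$ it is neither trivial nor cyclotomic.

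\subsection{Local units}
Let $\mathfrak U$ be the inverse limit of the principal units in the Lubin--Tate tower, and let $t_n$ be the torsion point $-\Omega\pi^{-n}$. Choose a coordinate $X$ on $\cG$ with $[\pi]X=\pi X+X^q$ and $z=X+\cdots$. For $u\in\mathfrak U$, let $g_u$ be the Coleman series, so that $g_u(t_n)=u_n$. Reduction modulo $p$ identifies these series with $1+X\FF_q[[X]]$ \cite{Cm}. Write $d\log g_u=f_u\,dz$. The next lemma is well known; compare \cite{SV}.

\begin{lemma}\label{lem:coleman}
Let $\Tr$ be the trace along $[\pi]$. There is an exact sequence
$$0\longrightarrow\mathfrak U\widehat\otimes_{\ZZ_p}W\xrightarrow{\ d\log\ }W[[X]]dX\xrightarrow{\ \Tr-1\ }W[[X]]dX\longrightarrow0.$$
\end{lemma}

\begin{proof}
It suffices to work modulo $p$. There $\Tr$ sends $\sum_{n\ge1}a_nX^n\,dX/X$ to $\sum a_{qn}X^n\,dX/X$, so $\Tr-1$ is surjective. The group $\mathfrak U/p$ is identified with the series over $\FF_q$ satisfying $a_{pn}=a_n^p$. The map $a\mapsto(a,a^p)$ induces $\FF_q\otimes_{\FF_p}\overline\FF_p\cong\overline\FF_p^{\,2}$. So extension of scalars gives exactly the series with $a_{qn}=a_n$.
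\end{proof}

Let $\cH$ be the $\omega_E^j$-component of $\mathfrak U\widehat\otimes W$. By local duality and the Euler characteristic formula, it is free of rank two over $\LL$ and is the only non-zero local Iwasawa cohomology group. Tensor powers of $\cH$ are taken over $\LL$.

For a finite order character $\chi$ of $\ooo^\times$ of conductor $p^n>1$, put
$$\log_\chi(u)=\sum_a\chi(a)^{-1}\log_pg_u([a]t_n),\qquad \exp^*_\chi(u)=\pi^{-n}\sum_a\chi(a)^{-1}f_u([a]t_n),$$
where $a$ runs over $(\ooo/p^n)^\times$. Put also $\exp_1^*(u)=f_u(0)$. Let $\delta(y)=\chi(y)y^k$, extended to $\Phi^\times$ by $\delta(\pi)=1$. On $\mathfrak U$ we have
\begin{equation}\label{eqn:functionals}
\cE(\delta)J_\delta=\log_\chi\quad(k=0,\ \chi\neq1),\qquad \cE(\delta)J_\delta=\Omega_p^{-1}\exp_\chi^*\quad(k=1).
\end{equation}
Indeed, for $\chi\ne1$ the function $\phi_p$ with $\widehat\phi_p=\chi1_{\ooo^\times}$ is supported on $\pi^{-n}\ooo^\times$, and $\cE(\delta)^{-1}=\pi^{nk}\phi_p(\pi^{-n})$. So \eqref{eqn:functionals} follows from \eqref{eqn:fourier}. For $\chi=1$, use $\sum_{t\in\cG[p]}f_u(t)=\pi f_u(0)$ and $\cE(\delta)^{-1}=1+1/p$.

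For the rest of this subsection let $j=1$. Map $\LL$ to $\LL_\cyc$ by sending $[a]$ to $a$ times its image in $\Gamma_\cyc$. We use two results.
\begin{itemize}
\item By Wiles' reciprocity law \cite{Wi}, the Kummer pairing of $u$ with a point $P$ of $\cG$ over $\Phi(t_n)$ is $\Tr_{\Phi(t_n)/\Phi}(\pi^{-n}z(P)f_u(t_n))$.
\item Kobayashi constructed points $d_n$ in the cyclotomic layers such that $\sum_\sigma\chi(\sigma)z(d_n^\sigma)=(-1)^{[n/2]}\tau(\chi)$ for $\chi$ of order $p^n>1$. The dual of $E^\pm\otimes\QQ_p/\ZZ_p$ is free of rank one. It has a generator $f^\pm$ with $\sum_\sigma f^\pm(d_n^\sigma)\sigma=\omega_n^\mp$ for $(-1)^n=\pm1$. See \cite[Theorems 3.2 and 7.1]{PR}.
\end{itemize}
The Kummer pairing therefore gives surjections $\Col^\pm:\cH\to\LL_\cyc$ (see \cite[\S4]{PR}), and
\begin{equation}\label{eqn:col}
\chi\circ\Col^\pm=(-1)^{[n/2]}\frac{\tau(\chi)}{\chi(\omega_n^\mp)}\exp_\chi^*
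\end{equation}
for $\chi$ as in Theorem A.

\begin{lemma}\label{lem:residual}
The maps $\mathbf 1\circ\Col^\pm$ are unit multiples of $\exp_1^*:\cH\to W$. The map $p\,X(t_1)^{-1}\log_{\omega_E}$ takes values in $W$ and is congruent to $-\exp_1^*$ modulo $p$.
\end{lemma}

\begin{proof}
The proof of Lemma \ref{lem:coleman} shows that $\exp_1^*$ is surjective. By Wiles' formula it is a unit multiple of the pairing with a generator of $\cG(p\ooo)$, which lies in both $E^+$ and $E^-$. This gives the first assertion.

Write $d\log g_u=\sum a_nX^ndX/X$. Since $X(t_1)^{q-1}=p$,
$$\log_{\omega_E}(u)=(q-1)X(t_1)\sum_{i\ge0}\frac{p^i\,a_{1+i(q-1)}}{1+i(q-1)}.$$
The term $i=1$ is $a_q/p$, and the other terms are integral. Finally $a_q\equiv a_1=f_u(0)\bmod p$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $D\in\boldsymbol\LL\otimes_\LL\cH^{\otimes t}$. If $\log_\chi^{\otimes t}(D)=0$ for all finite order characters $\chi$ of $\LL$, then $(\Col^\pm)^{\otimes t}(D)=0$.
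\end{lemma}

\begin{proof}
Let $\chi$ be a character of $\Gamma_\cyc$ of large conductor $p^n$, viewed on $\ooo^\times$, and put $l=\lceil n/2\rceil$. Let $\mu$ be the distribution of an integral power series $f$. We claim that
\begin{equation}\label{eqn:estimate}
\val_p\int_{a+p^l\ooo}\chi(y)(y-a)^i\,d\mu\ \geq\ -l+i(l-1)\qquad(a\in\ooo^\times,\ i\geq0).
\end{equation}
On $a+p^l\ooo$, the function $\chi$ is a root of unity times an additive character. Multiplying $\mu$ by an additive character translates $f$ by a torsion point, and translating $\mu$ by $-a$ multiplies $f$ by $e^{-a\Omega_pz}$. Both operations preserve integrality. Restricting to $p^l\ooo$ and rescaling amounts to $q^{-l}$ times the trace of functions along $[\pi^l]$, and this trace is divisible by $p^l$. The $i$-th moment is then obtained by applying $(\pi^l\Omega_p^{-1}\partial_z)^i$. This proves \eqref{eqn:estimate}.

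Choose representatives $a$ of $(\ooo/p^l)^\times$, and put
$$\Xi(f)=\sum_aa^{-1}\Big(p^l\int_{a+p^l\ooo}\chi\,d\mu\Big)[a]\ \in\ \oo_{\CC_p}[\ooo^\times].$$
Let $\delta$ be a finite order character of conductor at most $p^l$, or the identity character $\mathrm{id}$. By \eqref{eqn:estimate},
$$\delta(\Xi(f))\equiv p^l\Omega_pJ_{\chi\delta}(f\,dz)\pmod{p^{l-1}}.$$
Expand $D$ in products of basis elements of $\cH$. Twist the coefficients by $\chi$, and replace each basis element by its image under $\Xi$. This gives an integral measure $\Xi(D)$ on $\ooo^\times$ with
$$\delta(\Xi(D))\equiv(p^l\Omega_p)^tJ_{\chi\delta}^{\otimes t}(D)\pmod{p^{l-1}}.$$

By hypothesis the right side vanishes for $\delta$ of finite order. By Fourier inversion, the image of $\Xi(D)$ at level $p^{l'}$ is divisible by $p^{l-1-2l'}$ for $1\leq l'<l/2$. Take $l'=[l/4]$. Then $\mathrm{id}(\Xi(D))\to0$, and so $p^{lt}J_{\chi\cdot\mathrm{id}}^{\otimes t}(D)\to0$ as $n\to\infty$.

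The number $\cE(\chi\cdot\mathrm{id})^{-1}$ is $\pm p^{-n}$ times a Gauss sum modulo $p^n\ooo$. The Gauss sums of $\chi$ and $\chi^{-1}$ are divisible by $q^{[n/2]}$ and have product $\pm q^n$. So $\val_p\cE(\chi\cdot\mathrm{id})$ is bounded. Likewise $\val_p\tau(\chi)=l+O(1)$, and the denominator in \eqref{eqn:col} has valuation at most $1$. By \eqref{eqn:functionals} and \eqref{eqn:col}, the value of $(\Col^\pm)^{\otimes t}(D)$ at $\chi$ tends to zero as $\chi$ runs through the characters of the appropriate parity. By Weierstrass preparation this power series is zero.
\end{proof}

\subsection{The analytic and the algebraic element}
Let $j$ again be any integer prime to $q-1$. Let $\boldsymbol\lambda=[\rho]^{-1}$ be the inverse of the tautological character $G_F\to\LL^\times$. At each prime above $p$ it sends $\pi^na$ to $[a]$. Let $\overline\LL_N$ be the component of $W[(\ooo/p^N)^\times]$ corresponding to $\LL$, and put $\LL_N=\overline\LL_N/p^N$. Let $S$ be a set of Kolyvagin primes of $F_1/F$.

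\begin{prop}\label{prop:zan}
There is a multilinear form $\zan(h)$ with coefficients in $\boldsymbol\LL\otimes_\LL\cH^{\otimes g}$ such that
\begin{itemize}
\item[(i)] $\log_\chi^{\otimes g}\zan=A_\chi$ for all finite order characters $\chi$ of $\LL$;
\item[(ii)] if $j=1$, then $(\exp_\chi^*)^{\otimes g}\zan(\ord)=L(E/F^+,\chi^{-1},1)/\Omega^g$ for all finite order characters $\chi$ of $\Gamma_\cyc$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Q$ consist of the bad primes and one more prime. Choose this prime and $\fc$ so that their Frobenius elements generate $\Gal(F_1/F)$. Then $w_F$, $e_\fc(\boldsymbol\lambda)$ and the Euler factors at $Q$ are units in $\LL$.

Use formula \eqref{eqn:xi} for $\boldsymbol\lambda$, with the units and the class group of $S\cup\{v\mid p\}$ in place of those of $S$. This defines
$$\xi'\in H_{2g-1}\big(F^{(c)},\cS^0\otimes\LL_N(\boldsymbol\lambda_p)\big),\qquad \kappa(\xi')\in H_g\big(F^{(c)},\cD^\flat\otimes\LL_N(\boldsymbol\lambda_p)\big).$$
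Since $F_p=\Phi^g$, the module $\cD$ is the completed tensor product of $g$ copies of $\varprojlim_{\Tr}W[[X]]dX$. Let $\pi_i\in F_p^\times$ be $\pi$ in the $i$-th place. By Lemma \ref{lem:coleman}, the Koszul complex of $\pi_1-1,\dots,\pi_g-1$ on $\cD$ is a right resolution of $(\mathfrak U\widehat\otimes W)^{\widehat\otimes g}$. Its connecting homomorphism takes $\kappa(\xi')$ to the coinvariants of this module tensored with $\LL_N(\boldsymbol\lambda_p)$. For each large $m$, these coinvariants map to $\cH^{\otimes g}\otimes\LL_N$. Divide by the above units and let $\zan$ be the limit.

Let $\delta$ be one of the characters of $\LL$ in \eqref{eqn:functionals}, and put $V=\ZZ[F_p^\times/\oo_{F,p}^\times]$. By Shapiro's lemma, the class $\xi$ for $\delta\circ\boldsymbol\lambda$ can be viewed as a class on $F^{(c)}$ with coefficients tensored with $V$. The computation in $(*)$ shows that it is, up to sign, the image of $\delta(\xi')$ under the connecting homomorphism of the Koszul resolution of $\ZZ$ by $V$. The invariant pairing $(\omega,a)\mapsto J(a^{-1}\omega)$ between the twist of $\cD$ and $V$ makes the two Koszul complexes adjoint. Hence
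$$(\cE(\delta)J_\delta)^{\otimes g}\zan=A_S(\delta\circ\boldsymbol\lambda)$$
up to a sign independent of $\delta$, which we absorb in $\zan$.

Now (i) follows from \eqref{eqn:functionals}. For (ii), use also Proposition \ref{prop:derivative} and the identity $L(\psi^{-1}\chi^{-1},0)=L(E/F^+,\chi^{-1},1)$.
\end{proof}

Let $\Sigma$ consist of the bad primes and the primes above $p$, and put $\TT=\LL(1)\otimes\boldsymbol\lambda$. Cohomology over $W$ is defined by extension of scalars from $\ooo$. The local complexes at the bad primes are acyclic. The complex $R\Gamma(\oo_{F,\Sigma},\TT)$ is represented by a map $\partial:P^1\to P^2$ of free $\LL$-modules with $\mathrm{rank}\,P^1=\mathrm{rank}\,P^2+g$. Localization at the primes above $p$ is represented by maps $\loc_i:P^1\to\cH$.

Now extend scalars to $\overline\LL_N$. The primes of $S$ split in $F_N$. So the localization triangle shows that $R\Gamma(\oo_{F,\Sigma\cup S},\TT\otimes\overline\LL_N)$ is represented by
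$$(\partial_S,0):P^1\oplus\overline\LL_N^{\,S}\longrightarrow P^2\oplus\overline\LL_N^{\,S},$$
where $\partial_S$ extends $\partial$. The kernel is the $\omega_E^j$-part of the $S$-units of $F_N$, and its projection to $\overline\LL_N^{\,S}$ is given by the valuations. The maps $\loc_i$, and the maps $h_\fl$ modulo $p^N$, come from morphisms of complexes. We represent them on $P^1\oplus\overline\LL_N^{\,S}$, extending the given $\loc_i$.

Define $\zalg(h)\in\cH^{\otimes g}\otimes\LL_N$ by
$$(\alpha_1\otimes\dots\otimes\alpha_g)\,\zalg(h)=\det\big(\partial_S,\ \alpha_1\loc_1,\dots,\alpha_g\loc_g,\ (h_\fl)_{\fl\in S}\big)$$
for all $\alpha_i\in\Hom_\LL(\cH,\LL)$. We use the same symbol for the limit. The element $\zalg(\ord)$ is the corresponding determinant for $S=\emptyset$.

Let $\chi$ be a finite order character of $\LL$. After specializing at $\chi$ and inverting $p$, the map $\partial$ is surjective, because class groups are finite. Its kernel is $\UU^\chi$. The bases of $P^1$ and $P^2$ thus give a basis of $\wedge^g\UU^\chi$, which we use to normalize $R_\chi$. Computing the determinant on $\ker\partial_S$ gives
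\begin{equation}\label{eqn:zalg}
\log_\chi^{\otimes g}\zalg=R_\chi.
\end{equation}
For $\chi=\omega_E^j$, the integral cokernel of $\partial$ is the $\chi$-part of $\Cl(F_1)\otimes W$. So our basis is $p^{\mathrm{length}\,\Cl(F_1)^\chi}$ times a basis coming from the lattice of units.

\begin{lemma}\label{lem:primitive}
Let $\alpha:\cH\to\overline\FF_p$ be a non-zero $\LL$-linear map to the residue field. There is a set $S$ with $\alpha^{\otimes g}\zalg(\dl)\ne0$.
\end{lemma}

\begin{proof}
Let $\overline T$ be the residual representation of $\TT$. Let $Z\subset H^1(\oo_{F,\Sigma},\overline T)$ be the common kernel of the $\alpha\loc_i$, and let $Z^*$ be the dual Selmer group. They have the same dimension, say $r$.

Both $\overline T$ and its Cartier dual are non-trivial characters, and $F_1K_N/F$ is abelian. So restriction to $F_1K_N$ is injective on $Z$ and on $Z^*$. A group is not the union of two proper subgroups. Hence, given a non-zero class in each space, there is a prime split in $F_1K_N$ at which both have non-zero localization. Repeating this, we find $r$ primes such that $Z$ and $Z^*$ each map isomorphically onto the sum of the unramified local groups.

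By Poitou--Tate duality, relaxing the conditions at these primes does not enlarge $Z$. The maps $\dl$ are jointly injective on $Z$. So the matrix which defines $\alpha^{\otimes g}\zalg(\dl)$ has trivial kernel.
\end{proof}

\begin{prop}\label{prop:unit}
With the normalization of \eqref{eqn:zalg}, $u(\omega_E)\in\mathbf W^\times$.
\end{prop}

\begin{proof}
Let $\chi=\omega_E^j$ with $j$ prime to $q-1$. The functional $\log_\chi$ is non-zero on $\cH$ and takes values in a line over $W[1/p]$. So it is a constant times a surjection $\alpha:\cH\to W$. By Theorem \ref{thm:factor}, Proposition \ref{prop:zan} and \eqref{eqn:zalg},
$$\alpha^{\otimes g}\zan=u(\chi)\,\alpha^{\otimes g}\zalg.$$
Lemma \ref{lem:primitive} now shows that $u(\chi)\in\mathbf W$.

For every character $\chi$ of $\Gal(F_1/F)$, normalize $R_\chi$ by an integral basis multiplied by $p^{a-b}$. Here $a$ and $b$ are the lengths of the $\chi$-parts of the class group and of the roots of unity. For faithful $\chi$ this agrees with the previous normalization up to a unit. Let $F\subset L'\subset F_1$. Since $p\nmid[L':F]$, the unit lattice and the lattice of vectors in $\ft$ with integral coordinates are the sums of their eigenspaces. So $(h_{L'}/w_{L'})R_1$ over $L'$ is a unit times $\prod R_\chi$, the product being over the characters of $\Gal(L'/F)$.

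By Propositions \ref{prop:artin} and \ref{prop:cnf} for a generic $S$, the product $\prod u(\chi)$ over these characters has valuation zero. By M\"obius inversion, so does the product over the faithful characters of $\Gal(F_1/F)$. Each factor of the latter is integral, and so is a unit.
\end{proof}

\subsection{Proofs of Theorems A and B}
Take $j=1$, and abbreviate $(\Col^\pm)^{\otimes g}$ to $\Col^\pm$. Choose $S$ as in Lemma \ref{lem:primitive} for the reduction of $\exp_1^*$. By Lemma \ref{lem:residual}, $\Col^\pm\zalg(\dl)$ is a unit of $\mathbf W[[\Gamma_\cyc]]$. We have $\log_{\omega_E}^{\otimes g}\zan=u(\omega_E)\log_{\omega_E}^{\otimes g}\zalg$. So Lemma \ref{lem:residual} and Proposition \ref{prop:unit} show that $\Col^\pm\zan(\dl)$ is a unit as well.

Consider
$$D=\zan(\ord)\otimes\zalg(\dl)-\zan(\dl)\otimes\zalg(\ord)\ \in\ \boldsymbol\LL\otimes_\LL\cH^{\otimes2g}.$$
By Theorem \ref{thm:factor}, it is killed by $\log_\chi^{\otimes2g}$ for every finite order character $\chi$ of $\LL$. Lemma \ref{lem:transfer} therefore gives
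\begin{equation}\label{eqn:final}
\Col^\pm\zan(\ord)=\mathrm{unit}\cdot\Col^\pm\zalg(\ord)\qquad\text{in }\mathbf W[[\Gamma_\cyc]].
\end{equation}

Put $L_p^\pm=(\Omega^g/\Omega_E)\Col^\pm\zan(\ord)$. It satisfies \eqref{eqn:interp} by Proposition \ref{prop:zan}(ii) and \eqref{eqn:col}, and these values determine it. The values lie in $\mathbf W[\chi]\cap\CC_p=W[\chi]$. So they are unchanged if we apply a $W$-linear retraction $\mathbf W\to W$ to the coefficients. It follows that $L_p^\pm\in\LL_\cyc$.

The element $\Col^\pm\zalg(\ord)$ is the determinant of
$$\big(\partial,(\Col^\pm\loc_i)_i\big):P^1\otimes\LL_\cyc\longrightarrow(P^2\otimes\LL_\cyc)\oplus\LL_\cyc^g.$$
This map is defined over $\ooo[[\Gamma_\cyc]]$. The kernel of $\Col^\pm$ on $\cH\otimes\LL_\cyc$ is the annihilator of $E^\pm\otimes\QQ_p/\ZZ_p$. So by Poitou--Tate duality the map is a presentation of $X^\pm$. Since $\mathbf W[[\Gamma_\cyc]]$ is faithfully flat over $\LL_\cyc$, equation \eqref{eqn:final} proves Theorem A.

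Now specialize at the trivial character. By Lemma \ref{lem:residual} and Proposition \ref{prop:zan}(ii), $\mathbf 1(L_p^\pm)$ is a unit times $L(E/F^+,1)/\Omega_E$. The kernel of $\exp_1^*$ is the annihilator of $E(\Phi)\otimes\QQ_p/\ZZ_p$. So the specialized matrix presents the dual of
$$\Sel_p(E/F)=\Sel_p(E/F^+)\otimes_{\ZZ_p}\ooo.$$
This group is finite exactly when the determinant is non-zero, and its length is then the valuation of the determinant. Theorem B follows.\qed

\section{The strong Rubin--Stark conjecture}\label{sec:strong}
We now prove Theorem C; the curve $E$ plays no role here. Let $K_\infty$ be the $\ZZ_p^2$-extension of $K$, and put $\Gamma=\Gal(FK_\infty/F)$. For a quadratic character $\chi$ we may use coefficients in $\ZZ_p$. Put $\TT=\ZZ_p[[\Gamma]](1)\otimes\chi$. The conjecture of \cite[\S3.1]{Bu} asserts that one element of $\wedge^gH^1(F,\TT)$ specializes to the $\chi$-parts of the Rubin--Stark elements in the layers of $FK_\infty/F$. As in \cite[\S5]{Bu}, $\chi$ is assumed non-trivial at the finite primes whose Euler factors are removed.

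\subsection{A necessary condition}
Let $X$ be the inverse limit of the $\chi$-parts of the $p$-class groups in $F(\chi)K_\infty$, and put $U=(\oo_{F(\chi)}^\times\otimes\ZZ_p)^\chi$. The character $\chi$ is non-trivial at the primes above $p$. So the cohomology of $\TT$, with ramification allowed only at $p$ and the conductor of $\chi$, is computed by a complex of free modules in degrees $1$ and $2$ with $H^2=X$. By descent, $X_\Gamma$ is the $\chi$-part of the $p$-class group of $F(\chi)$, and similarly in every layer. Descent also gives
$$\mathrm{coker}\big(H^1(F,\TT)\to U\big)\cong H_1(\Gamma,X).$$

By the analytic class number formula for $F(\chi)$ and $F$, the Rubin--Stark element over $F$ generates a submodule of index $\#X_\Gamma$ in $\wedge^gU$. The Rubin--Stark elements in the tower project to unit multiples of it. So the conjecture implies
$$\#H_1(\Gamma,X)\le\#X_\Gamma.$$
This fails if $X\cong\FF_p$, since then $H_1(\Gamma,X)\cong\FF_p^2$. We construct such an example.

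\subsection{The example}
Let $\chi$ be a quadratic character of $G_K$ which differs from its conjugate $\chi'$. Then $\widetilde K=K(\chi,\chi')$ is dihedral of degree $8$ over $\QQ$. Both characters equal $-1$ on the non-trivial central element. Choose a real quadratic field $F_0^+\not\subset\widetilde K$ and put $F_0=F_0^+K$.

Let $p$ be an odd prime which splits in $F_0^+$, has Frobenius of order $4$ in $\widetilde K$, and does not divide the class number of $F_0(\chi)$. There are infinitely many such $p$. They are inert in $K$ and satisfy $\chi(p)=-1$.

Write $\Gamma=\Gal(F_0K_\infty/F_0)$. Let $M$ be the layer of $F_0(\chi)K_\infty/F_0(\chi)$ with group $\Gamma/\Gamma^p$. Over $F_0$ the module $H^2$ vanishes by Nakayama's lemma. So the $\chi$-part of the $p$-class group of $M$ is trivial, and $U_M=(\oo_M^\times\otimes\ZZ_p)^\chi$ is free of rank two over $\ZZ_p[\Gamma/\Gamma^p]$.

By Kummer theory and Chebotarev's theorem, there is a prime $\fl$ of $F_0$ of degree one such that
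\begin{itemize}
\item $\fl$ splits completely in $M(\mu_p)$, and $\chi'(\fl)=-1$;
\item the $p$-th power residue symbols above $\fl$ map $U_M$ onto the augmentation ideal of $\FF_p[\Gamma/\Gamma^p]$.
\end{itemize}
The second condition can be met because this ideal has two generators. Let $u$ be an element of the $\chi$-part of the $p$-completed $\fl$-units of $F_0(\chi)$, with valuation $1$ at a chosen prime above $\fl$. Choose a ramified character of $F_{0,\fl}^\times$ of order $p$ which is non-trivial on $u$.

The proof of Lemma \ref{lem:GW} extends this local character to a character of $F_0^+$ of order $p$ which is trivial above $p$. The Kummer extension in that proof has $p$-power degree over $F_0^+(\mu_p)$. So we may require that the other ramified primes have the non-trivial central element as Frobenius in $\widetilde K$. Let $F^+$ be the field cut out by this character. It is totally real of degree $2p$, and $p$ splits completely in it. Put $G=\Gal(F/F_0)=\langle\sigma\rangle$. Among the primes ramified in $F/F_0$, the character $\chi$ is trivial only at $\fl$.

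\begin{proof}[Proof of Theorem C]
We show that $X\cong\FF_p$ for this field $F$. Let $\fM$ be the maximal ideal of $R=\ZZ_p[[\Gamma\times G]]$. By genus theory for $MF/M$, the group $X_{\Gamma^p\times G}$ is the cokernel of the residue symbols on $U_M$, which is $\FF_p$. We have $\delta-1\in\fM^2$ for $\delta\in\Gamma^p$. Hence
\begin{equation}\label{eqn:genus}
X/\fM X\cong\FF_p,\qquad \fM X=(\sigma-1)X+\fM^2X.
\end{equation}

Let $\Sigma$ consist of the primes of $F_0$ which lie above $p$ or ramify in $F(\chi)$. Put $Y=H^2(\oo_{F_0,\Sigma},R(1)\otimes\chi)$. The primes above $\fl$ have unbounded residue degree in the tower, so their classes vanish in the limit under norms. Therefore $X\subset Y$.

The local invariant at $\fl$ gives $Y/\fM Y\cong\FF_p$. So $Y\cong R/\mathfrak J$ for an ideal $\mathfrak J$. The image of $\mathfrak J$ in $\fM/\fM^2$ is the image of the Bockstein map
$$H^1(\oo_{F_0,\Sigma},\mu_p\otimes\chi)\longrightarrow\fM/\fM^2.$$
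By local class field theory, this map sends $u$ to $\pm(\mathrm{rec}_\fl(u)-1)$. The element $\mathrm{rec}_\fl(u)$ lies in $\Gamma^p\times G$ and has non-trivial component in $G$. Thus $\sigma-1\in\mathfrak J+\fM^2$.

Since $\mathfrak J$ kills $X$, equation \eqref{eqn:genus} gives $\fM X=\fM^2X$. By Nakayama's lemma $\fM X=0$, and so $X\cong\FF_p$.
\end{proof}

\end{document}
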